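# The generic singularities of simply laced Schubert varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the generic singularities of all Schubert varieties of types A, D and E. They are the cones of highest weight vectors attached to connected ADE Dynkin diagrams with one marked node. We also characterize the irreducible components of the singular locus by an explicit graph of roots. This graph determines the singularity and decides whether it is Gorenstein.

## 1. Introduction

Let $G$ be a complex semisimple group with simply laced root system $\Phi$, normalized by $(\alpha,\alpha)=2$. Fix a maximal torus and a Borel subgroup $T\subset B$. Let $W$ be the Weyl group, $U^-$ the unipotent radical of the opposite Borel subgroup, and $X_w=\overline{BwB/B}$. For $v\le w$, a neighbourhood of $v$ in $X_w$ is the product of an affine space and the *slice*
$$Y_{v,w}=X_w\cap U^-vB/B,$$
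a normal affine variety of dimension $\ell(w)-\ell(v)$ [KL, BL]. If $X_v$ is an irreducible component of $\operatorname{Sing}X_w$, the slice has an isolated singularity, called the *generic singularity* of $X_w$ along $X_v$. Schubert varieties in $G/P$ reduce to this setting by pullback.

### Previous results

In type A, the components of the singular locus were found in [BW, Co, KLR, M1]. Cortez [Co] and Manivel [M2] showed that the generic singularities are the cones over $\mathbb P^a\times\mathbb P^b$ and over even-dimensional quadrics.

Brion and Polo [BP] identified certain slices with orbit closures of highest weight vectors, and settled the minuscule and cominuscule Schubert varieties. Perrin [P] used this to find the Gorenstein locus in the minuscule case. He recorded the problem of components and generic singularities as open outside type A.

There are pointwise tests for smoothness and rational smoothness in general type [BL, CK]. The most recent is the lookup conjecture of Boe and Graham, proved by Gaetz and Gao [GG]. These tests do not identify the singularity.

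Dou [D] proved the Woo–Yong conjecture on the Gorenstein locus in type A and disproved it in type D. In every type, he showed that the non-Gorenstein locus is the union of the non-$\mathbb Q$-Gorenstein locus and the generically non-Gorenstein singular components. To my knowledge, the generic singularities had not been classified in types D and E.

### New results

Let $\Delta$ be a connected ADE diagram and $\alpha$ a node. In the corresponding simple group, with Lie algebra $\mathfrak g$, let $L$ be the Levi subgroup with simple roots $\Delta\setminus\{\alpha\}$. Put
$$\mathcal C(\Delta,\alpha)=L\cdot\mathfrak g_{-\alpha}\subset\mathfrak g .$$
This cone is singular unless $\alpha$ is an end node of a diagram of type A. The singular ones are the cones over the following minimally embedded varieties. Here $Q^{2m}$ is a smooth quadric and $\mathbb S_n$ is the spinor variety of $D_n$.

| $\Delta$ | Base of the cone |
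|---|---|
| $A_n$ | $\mathbb P^a\times\mathbb P^b$, with $a,b\ge1$ and $a+b=n-1$ |
| $D_n$ | $\mathrm{Gr}(2,n)$; $\mathbb P^a\times Q^{2m}$, with $a\ge0$, $m\ge1$ and $a+m=n-2$ |
| $E_n$ | $\mathbb S_{n-1}$; $\mathrm{Gr}(3,n)$; $\mathbb P^1\times\mathrm{Gr}(2,n-1)$; $\mathbb P^1\times\mathbb P^2\times\mathbb P^{n-4}$; $\mathbb P^{n-5}\times\mathrm{Gr}(2,5)$; $\mathbb P^{n-6}\times\mathbb S_5$; $\mathbb P^{n-7}\times E_6/P_1$ if $n\ge7$; $E_7/P_7$ if $n=8$ |

For $v\le w$, define a graph $\Gamma(v,w)$ with vertex set
$$E(v,w)=\{\beta\in\Phi^+ : v<s_\beta v\le w\}.$$
Distinct vertices $\beta,\gamma$ are adjacent, written $\beta\sim\gamma$, if either

- $(\beta,\gamma)\ge0$ and both $s_\beta s_\gamma v$ and $s_\gamma s_\beta v$ are $\le w$; or
- $(\beta,\gamma)=-1$ and at least one of them is $\le w$.

**Theorem A.** *If $X_v$ is an irreducible component of $\operatorname{Sing}X_w$, then $Y_{v,w}$ is isomorphic to a cone $\mathcal C(\Delta,\alpha)$. The abstract graph $\Gamma(v,w)$ determines this cone up to isomorphism.*

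*Every singular cone $\mathcal C(\Delta,\alpha)$ occurs for $G$ of type $\Delta$. The cones that occur for groups of type D are exactly those in the first two rows of the table.*

**Theorem B.** *$X_v$ is an irreducible component of $\operatorname{Sing}X_w$ if and only if $\Gamma(v,w)$ is regular of valency $\ell(w)-\ell(v)-1$, is not complete, and has the following property.*

> $(\square)$ *If $\gamma,\delta$ are distinct nonadjacent neighbours of $\beta$, then $\gamma+\delta-\beta$ is a vertex, adjacent to $\gamma$ and $\delta$ but not to $\beta$.*

**Corollary C.** *Let $X_v$ be a component of $\operatorname{Sing}X_w$. Write the base of its cone as a product $Z=Z_1\times\dots\times Z_r$ of flag varieties of Picard number one.*

1. *$X_w$ is Gorenstein at the generic point of $X_v$ if and only if all edges of $\Gamma(v,w)$ lie in the same number of triangles.*
2. *We have $r\le3$ and $\operatorname{Cl}(Y_{v,w})\cong\mathbb Z^{r-1}$.*
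3. *The tangent cone of $X_w$ at $v$ is reduced and normal, and the multiplicity is $\deg Z$.*
4. *The Kazhdan–Lusztig polynomial is $P_{v,w}=\sum_{2i\le\dim Z}\big(b_{2i}(Z)-b_{2i-2}(Z)\big)q^i$.*

Theorem B and Corollary C(1) extend Perrin's description by essential and Gorenstein holes to all simply laced Schubert varieties. The non-simply-laced types are not treated here.

### Method

We restrict to fixed loci of subtori, as in [Br, BB], and use tangent spaces along $T$-curves, as in [CK]. This yields $(\square)$ from the two singular Schubert varieties of $SL_4$. Since all roots lie on a sphere, the parallelograms in $(\square)$ are rectangles, which leaves three kinds of graph. In the main case we construct enough vector fields to make the projectivized slice homogeneous. The type A classification is not used.

## 2. Preliminaries

Fix $v\le w$. Write $Y=Y_{v,w}$, $A=\mathbb C[Y]$, $d=\dim Y$, $E=E(v,w)$ and $\Gamma=\Gamma(v,w)$. Let $\tau_\beta$ be the set consisting of $\beta$ and its neighbours.

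### 2.1. Coordinates

Let $N=\Phi^+\cap v\Phi^+$. An ordered product of the root subgroups $U_{-\alpha}$, $\alpha\in N$, identifies $U^-vB/B$ with $\mathbb C^N$. The origin is $v$, and the coordinate function $x_\alpha$ has weight $\alpha$. The $T$-stable curves are the axes $C_\alpha$. We have $C_\alpha\setminus0\subset Bs_\alpha vB/B$, so $C_\alpha\subset Y$ exactly when $\alpha\in E$.

Height gives $A$ a positive grading. By Borel's fixed point theorem, every closed $T$-stable subset of positive dimension contains an axis. Hence the projection
$$\pi:Y\to\mathbb C^E$$
satisfies $\pi^{-1}(0)=\{0\}$ and is finite. In particular $|E|\ge d$. If $Y$ is smooth, it is equivariantly isomorphic to its tangent space at $0$, and $\pi$ is an isomorphism.

### 2.2. Restriction to subsystems

Let $V$ be a real subspace spanned by roots. Let $S_V\subset T$ be the identity component of the common kernel of the roots in $V$. The reduced fixed locus of $S_V$ in $Y$ is $Y^V=Y\cap\mathbb C^{N\cap V}$. Since $\pi$ is finite and $S_V$ is connected,
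$$Y^V=\pi^{-1}(\mathbb C^{E\cap V})\quad\text{as sets.}\tag{1}$$

The centralizer of $S_V$ has root system $\Phi\cap V$. Let $W_V$ be its Weyl group, and define $v_V\in W_V$ by $v_V(\Phi^+\cap V)=v\Phi^+\cap V$. The orbit of $v$ under the centralizer is its flag variety. This orbit meets $X_w$ in the union of the Schubert varieties indexed by the Bruhat order ideal
$$J_V=\{z\in W_V: zv_V^{-1}v\le w\}$$
(see [BB]). So the irreducible components of $Y^V$ are the slices $Y_{v_V,z}$, where $z\ge v_V$ is maximal in $J_V$.

If $Y\setminus0$ is smooth, then so is $Y^V\setminus0$. In that case the components of $Y^V$ are smooth away from $0$ and meet only at $0$.

**Rank two.** All Schubert varieties of type $A_1\times A_1$ or $A_2$ are smooth. Inspecting these two Weyl groups shows that, for distinct $\beta,\gamma\in E$ spanning $V$,
$$\beta\sim\gamma\iff C_\beta\text{ and }C_\gamma\text{ lie in a common component of }Y^V.\tag{2}$$
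Moreover,
$$\alpha,\alpha'\in N,\ \ \alpha+\alpha'\in E\ \Longrightarrow\ \alpha,\alpha'\in E\text{ and }\alpha\sim\alpha'.\tag{3}$$
Indeed, in (3) we have $v_V=1$, and $J_V$ contains the longest element.

**Rank three.** The only singular Schubert varieties are $X_{3412}$ and $X_{4231}$ in type $A_3$. Their singular loci are $X_{1324}$ and $X_{2143}$ [BL]. Write $ij$ for the root $e_i-e_j$. Up to rescaling coordinates, $\pi$ embeds their generic singularities in $\mathbb C^4$ as
$$x_{12}x_{24}=x_{13}x_{34}\qquad\text{and}\qquad x_{13}x_{24}=x_{14}x_{23},\tag{4}$$
respectively. Each graph is a 4-cycle whose two pairs of opposite vertices have the same sum.

**Lemma 2.1.** *$\Gamma$ is connected.*

*Proof.* The $T$-fixed points of the irreducible projective variety $\operatorname{Proj}A$ correspond to $E$. Join two of them by a connected curve. Borel's theorem, applied to the closure of its $T$-orbit in the Chow variety, gives a connected $T$-stable curve through both points. Components of this curve meet only at fixed points. Each component comes from a two-dimensional $T$-orbit in $Y$, which lies in $Y^V$ for a plane $V$. Now apply (2). ∎

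### 2.3. Minuscule cones

A *minuscule cone* is the cone of highest weight vectors in an irreducible module, for a simply laced semisimple group, whose weights are all Weyl conjugate. We assume that every simple factor acts nontrivially. The *weight graph* joins two weights when their difference is a root. Each $\mathcal C(\Delta,\alpha)$ is a minuscule cone. We need the following standard facts.

**Lemma 2.2.**

1. *The weight graph determines the cone.*
2. *If the graph has diameter two, the base is $\mathbb P^a\times\mathbb P^b$, $Q^{2m}$, $\mathrm{Gr}(2,n)$, $\mathbb S_5$ or $E_6/P_1$. In the last two cases, two nonadjacent vertices have $6$ and $8$ common neighbours, respectively.*
3. *If the diameter is at least three, each neighbour of a vertex $\varpi$ is one of three pairwise nonadjacent neighbours of $\varpi$.*

*Proof.* Weights pair with roots to $0$ or $\pm1$, whereas a nonzero element of the root lattice pairs with some root to at least $2$. By induction, the difference of two weights is a sum of orthogonal roots,
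$$\varpi-\varpi'=\nu_1+\dots+\nu_r,\qquad(\varpi,\nu_i)=1.$$
A step along an edge changes the squared distance to $\varpi'$ by at most $2$, so $r$ is the graph distance. The graph therefore determines the weights up to isometry, and the roots are its edge vectors. This proves the first statement. The second is read from the list of minuscule weights.

For a pair at maximal distance, every simple factor contributes some $\nu_i$. The Weyl group is transitive on pairs $(\varpi,\nu)$ with $\nu$ in a given factor and with pairing $1$. The vertices $\varpi-\nu_i$ are pairwise nonadjacent, so the third statement follows. ∎

## 3. Necessity in Theorem B

In Sections 3, 5 and 6 we assume that $X_v$ is a component of $\operatorname{Sing}X_w$. Thus $Y$ is singular exactly at $0$.

**Lemma 3.1.** *For $\beta\in E$ and $p\in C_\beta\setminus0$, the projection $T_pY\to\mathbb C^{\tau_\beta}$ is an isomorphism. In particular, $\Gamma$ is regular of valency $d-1$.*

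*Proof.* The torus $S_{\mathbb R\beta}$ fixes $p$. As $V$ runs over the root planes containing $\beta$, we have
$$\mathbb C^N=C_\beta\oplus\bigoplus_V\mathbb C^{(N\cap V)\setminus\{\beta\}}.$$
Different summands share no weight of this torus. Since $Y$ is smooth at $p$, it follows that $T_pY/C_\beta=\bigoplus_V T_pY^V/C_\beta$. Only one component of $Y^V$ passes through $p$. It is a smooth slice, so by (2) it projects isomorphically onto $\mathbb C^{\tau_\beta\cap V}$. ∎

If $\Gamma$ were complete, then $|E|=d$. By (1) and Lemma 3.1, the fibre of $\pi$ through $p$ would be one reduced point. The finite map $\pi$ would then be birational, hence an isomorphism onto $\mathbb C^E$. So $\Gamma$ is not complete.

To prove $(\square)$, let $\gamma,\delta$ be distinct nonadjacent neighbours of $\beta$, and let $V$ be the span of the three. Let $Y'$ be the unique component of $Y^V$ containing $C_\beta$. Every irreducible subset of $Y^V$ meeting $Y'\setminus0$ lies in $Y'$. By (2), $Y'$ therefore contains $C_\gamma$ and $C_\delta$, and its graph is an induced subgraph of $\Gamma$.

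This subgraph is not complete, so $Y'$ is singular. Its singularity is isolated, so it is one of the cones (4). This gives $(\square)$.

## 4. The Euclidean geometry of the graph

In this section we assume only that $\Gamma$ is a connected, regular, non-complete graph on a set $E\subset\Phi^+$, and that it satisfies $(\square)$.

Distinct positive roots are at squared distance $2$, $4$ or $6$, according as their inner product is $1$, $0$ or $-1$. If $\gamma,\delta$ are distinct nonadjacent neighbours of $\beta$, the equality $|\gamma+\delta-\beta|^2=2$ gives
$$(\gamma-\beta)\perp(\delta-\beta),\qquad\text{that is,}\qquad(\gamma,\delta)=(\gamma,\beta)+(\beta,\delta)-2.\tag{5}$$

For vertices $\alpha,\alpha'$ at graph distance two, the *interval* $I(\alpha,\alpha')$ consists of $\alpha$, $\alpha'$ and their common neighbours. Put $\theta=\alpha+\alpha'$. By $(\square)$, the interval is stable under the *antipode* map $\gamma\mapsto\gamma^*=\theta-\gamma$.

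**Lemma 4.1.**

1. *Two distinct vertices of an interval $I$ are nonadjacent exactly when they are antipodal. For every $\gamma\in I$ we have $I=I(\gamma,\gamma^*)$.*
2. *Every edge lies in an interval and has squared length $2$ or $4$.*

*Proof.* Let $\gamma,\delta$ be distinct nonadjacent common neighbours of $\alpha,\alpha'$. By (5), the squared sides of the quadrilateral $\alpha\gamma\alpha'\delta$ have the same sum as its squared diagonals. For any quadrilateral these sums differ by $|\alpha+\alpha'-\gamma-\delta|^2$. Hence $\delta=\gamma^*$. It follows that $I\subset I(\gamma,\gamma^*)$, and equality holds by symmetry.

Suppose $\beta\sim\gamma$ and $\tau_\beta=\tau_\gamma$. There is a vertex $\varepsilon$ at distance two from $\beta$. It has the same common neighbours with $\beta$ as with $\gamma$. Their centroid is both $(\beta+\varepsilon)/2$ and $(\gamma+\varepsilon)/2$, which is absurd. So every edge lies in an induced path of length two, and (5) bounds its squared length by $6-2$. ∎

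Call an edge *short* or *long* according as its squared length is $2$ or $4$. Call an interval *wide* if it contains a long edge. In a wide interval, (5) gives $|\alpha-\alpha^*|^2=6$ and $(\alpha,\theta)=1$ for every vertex $\alpha$.

**Lemma 4.2.** *Let $I$ be wide. If $\varepsilon\notin I$ has a neighbour in $I$, then it is adjacent to exactly one vertex of each antipodal pair.*

*Proof.* It is adjacent to at most one, by Lemma 4.1. Suppose $\varepsilon\sim\alpha\in I$, and $\varepsilon$ is adjacent to neither $\eta$ nor $\eta^*$. By (5), $\varepsilon-\alpha$ is orthogonal to $(\eta-\alpha)+(\eta^*-\alpha)=\alpha^*-\alpha$. Then $|\varepsilon-\alpha^*|^2\ge8$, which is impossible. ∎

A *grid* is a Cartesian product of two complete graphs, each with at least two vertices.

**Lemma 4.3.** *If some wide interval has four vertices, then $\Gamma$ is a grid.*

*Proof.* Let the interval be $\{\beta,\gamma,\beta^*,\gamma^*\}$, with $\beta\gamma$ long. By Lemma 4.2, the neighbours of $\beta$ split into two disjoint sets $K\subset\tau_\gamma$ and $K'\subset\tau_{\gamma^*}$.

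*No edge joins $K$ to $K'$.* Suppose $\kappa\in K$ is adjacent to $\kappa'\in K'$. Then $\kappa\ne\gamma$ and $\kappa'\ne\gamma^*$. The wide interval $I(\gamma,\kappa')$ contains $\beta$ and $\kappa$ but not $\gamma^*$. So $\gamma^*$ is adjacent to $\kappa$ or to the antipode of $\kappa$ in that interval. This produces a vertex adjacent to all of $\beta,\gamma,\gamma^*$. But the only common neighbours of $\gamma,\gamma^*$ are $\beta,\beta^*$.

*Both sets are cliques.* If $\eta,\eta'\in K'$ were distinct and nonadjacent, then $\eta'$ would violate Lemma 4.2 for $I(\gamma,\eta)$. If $\eta,\eta'\in K$ were distinct and nonadjacent, then $I(\eta,\eta')$ would contain the long edge $\beta\gamma$, and $\gamma^*$ would violate Lemma 4.2 for it.

Now consider the vectors $\kappa+\kappa'-\beta$, with $\kappa\in K\cup\{\beta\}$ and $\kappa'\in K'\cup\{\beta\}$. They are vertices by $(\square)$, and are distinct by (5). Take distinct $\kappa_1,\kappa_2\in K$ and $\kappa'\in K'$. The vertex $\kappa_2$ is not adjacent to $\kappa_1+\kappa'-\beta$, since otherwise it would lie in $I(\kappa_1,\kappa')$. So $(\square)$ at $\kappa_1$ gives
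$$\kappa_1+\kappa'-\beta\ \sim\ \kappa_2+\kappa'-\beta.$$
The same holds with $K$ and $K'$ exchanged. Thus $\Gamma$ contains a grid of valency $|K|+|K'|$. By regularity and connectedness, this grid is all of $\Gamma$. ∎

**Lemma 4.4.** *Let $I\ne E$ be a wide interval with $2k\ge6$ vertices. Every triangle having an edge in $I$ has an even number of long edges. If $k\ge4$, then $\Phi$ contains a subsystem of type $E_6$.*

*Proof.* Take any $\varepsilon\notin I$ adjacent to $I$; one exists by connectedness. Let $\beta_1,\dots,\beta_k$ be its neighbours in $I$. Put $a_i=(\varepsilon,\beta_i)\in\{0,1\}$ and $t=(\varepsilon,\theta)$. Applying (5) to the path $\varepsilon\sim\beta_j\sim\beta_i^*$ gives
$$t-a_i\in\{0,-1\},\qquad(\beta_i,\beta_j)=a_i+a_j-1-t\quad(i\ne j).\tag{6}$$

Put
$$\varepsilon'=\varepsilon+\beta_1^*-\beta_2=\varepsilon+\beta_2^*-\beta_1.$$
This is the antipode of $\beta_2$ in $I(\varepsilon,\beta_1^*)$, and of $\beta_1$ in $I(\varepsilon,\beta_2^*)$. Hence $\varepsilon'\notin I$, and its neighbours in $I$ are $\beta_1^*,\beta_2^*,\beta_3,\dots,\beta_k$. Also $(\varepsilon',\theta)=t$.

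Suppose $t\ne0$. Then either $t=1$ and all $a_i=1$, or $t=-1$ and all $a_i=0$. In both cases $(\beta_1,\beta_3)=0$. The same argument for $\varepsilon'$ gives $(\beta_1^*,\beta_3)=0$. This contradicts $(\theta,\beta_3)=1$, so $t=0$.

By (6), the three inner products in a triangle $\varepsilon\beta_i\beta_j$ or $\beta_i\beta_j\beta_l$ have odd sum. In a triangle inside $I$, replacing a vertex by its antipode changes two inner products by $c\mapsto1-c$, which preserves this parity. Short edges have inner product $1$ and long edges have inner product $0$. The first assertion follows.

Let $k\ge4$. By (6), at most one $a_i$ vanishes, so we may assume $a_1=a_2=a_3=1$. Then $(\varepsilon',\beta_j)=1-a_j$ for $j\ge3$. At most one of these numbers vanishes, so $a_4=0$. By (6), the roots
$$\beta_1,\quad\beta_2-\beta_1,\quad\beta_3-\beta_2,\quad\beta_4^*-\beta_3,\quad\beta_4$$
form a Dynkin chain, and $\varepsilon-\beta_3$ is attached only to its middle node. This is the diagram $E_6$. ∎

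Since every long edge lies in a wide interval, we obtain three cases.

**Proposition 4.5.** *At least one of the following holds.*

- (i) *$\Gamma$ is a grid.*
- (ii) *$E$ is a single interval.*
- (iii) *Every triangle has zero or two long edges.*

**Lemma 4.6.** *Assume (iii), and let $\Psi\subset\Phi$ be the set of differences of endpoints of short edges. For $\mu\in\Psi$, the reflection $s_\mu$ is an automorphism of $\Gamma$, and $s_\mu\alpha\in\tau_\alpha$ for all $\alpha\in E$. In particular, $\Psi$ is a root system.*

*Proof.* Triangles have squared sides $(2,2,2)$ or $(2,4,4)$, so they are acute. For $\alpha\sim\gamma$, it follows from (5) and $(\square)$ that
$$\tau_\alpha\setminus\tau_\gamma=\{\delta\in\tau_\alpha\setminus\{\alpha\}:\delta-\alpha\perp\gamma-\alpha\},\qquad
\tau_\gamma\setminus\tau_\alpha=(\tau_\alpha\setminus\tau_\gamma)+\gamma-\alpha.$$
Thus $\tau_\gamma$ is determined by the Euclidean configuration $(\alpha,\gamma,\tau_\alpha)$. If an isometry $g$ satisfies $g\alpha\in E$ and $g\tau_\alpha=\tau_{g\alpha}$ at one vertex, it therefore does so at every vertex.

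Let $\beta,\beta+\mu$ be a short edge. The reflection $s_\mu$ exchanges its endpoints. It fixes their common neighbours, which are equidistant from the endpoints by (iii). It translates the other neighbours of $\beta$ by $\mu$. So $s_\mu\tau_\beta=\tau_{\beta+\mu}$, and $s_\mu$ is an automorphism.

The property $s_\mu\alpha\in\tau_\alpha$ holds at $\beta$. We show that it passes from $\alpha$ to a neighbour $\gamma$. There is nothing to prove if $(\gamma,\mu)=0$. Also $\gamma\ne\pm\mu$, because $s_\mu\gamma$ is positive. So, changing the sign of $\mu$ if necessary, assume $(\gamma,\mu)=-1$.

- If $(\alpha,\mu)=0$, then $\gamma$ and $\gamma+\mu$ are neighbours of $\alpha$ at squared distance $2$. They are adjacent by (5).
- If $(\alpha,\mu)=-1$, then $\gamma-\alpha\perp\mu$. So $\gamma$ and $\alpha+\mu$ are nonadjacent neighbours of $\alpha$, and $(\square)$ gives $\gamma\sim\gamma+\mu$.
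- If $(\alpha,\mu)=1$, then $(\gamma-\alpha,-\mu)\ne0$, so $\gamma\in\tau_{\alpha-\mu}$. A triangle $\alpha,\alpha-\mu,\gamma$ would have a right angle at $\alpha-\mu$. Hence $\gamma=\alpha-\mu$ and $s_\mu\gamma=\alpha$. ∎

**Lemma 4.7.** *Assume (iii). There are rational linear forms $h,h'$ such that $h=1$ on $E$, and $h'$ vanishes on short edge vectors and takes the values $\pm1$ on long ones.*

*If there is no long edge, then $\Gamma$ is the weight graph of some $\mathcal C(\Delta,\beta)$, with $\Delta$ the diagram of a subsystem of $\Phi$.*

*Proof.* Let $\Pi$ be the base of $\Psi^+=\Psi\cap\Phi^+$. By Lemma 4.6, the $W(\Psi)$-orbits in $E$ are the connected components of the graph of short edges. Choose $\beta\in E$ of minimal height. Then $(\beta,\mu)\le0$ for all $\mu\in\Psi^+$.

Suppose there is no long edge. Then $E=W(\Psi)\beta$, and two vertices are adjacent exactly when their difference lies in $\Psi$. The set $\Delta=\Pi\cup\{\beta\}$ consists of positive roots with pairwise nonpositive inner products. So it is linearly independent and forms a Dynkin diagram. This diagram is connected, because no component of $\Psi$ is orthogonal to $E$. All assertions follow in this case, with $h'=0$.

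Suppose there is a long edge. By connectedness, every orbit meets a long edge. So $\beta$ has a neighbour $\delta$ joined to it by a long edge; choose one of minimal height. Let $\mu\in\Psi^+$. If $(\beta,\mu)=0$, minimality gives $(\delta,\mu)\le0$. If $(\beta,\mu)=-1$, then $(\delta,\mu)=(\delta,\beta+\mu)$. This is $0$ by (iii) when $\delta\sim\beta+\mu$, and is $-1$ by (5) otherwise. Thus $\Pi\cup\{\beta,\delta\}$ has pairwise nonpositive inner products and is linearly independent.

By (5) and (iii), two vertices joined to a given vertex by long edges are joined to each other by a short edge. Hence $E=W(\Psi)\beta\cup W(\Psi)\delta$, and every long edge joins these two orbits. Define $h,h'$ to vanish on $\Pi$, with $h(\beta)=h(\delta)=h'(\delta)=1$ and $h'(\beta)=0$. ∎

## 5. Charts and divisors

We return to the isolated singularity $Y$. Adjacent vertices have nonnegative inner product by Lemma 4.1. So (3) shows that *no element of $E$ is a sum of two elements of $N$*. In particular, any three elements of $E$ are linearly independent.

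The open sets $\Omega_\beta=Y\cap\{x_\beta\ne0\}$, for $\beta\in E$, cover $Y\setminus0$.

**Lemma 5.1.** *$\mathbb C[\Omega_\beta]$ is the polynomial ring over $\mathbb C[x_\beta^{\pm1}]$ in the variables $x_\gamma$ with $\gamma\sim\beta$.*

*Proof.* Let $\rho$ be the half-sum of the positive roots and put $\rho'=v\rho$. Then $N$ is the set of roots pairing positively with both $\rho$ and $\rho'$. The vector
$$\lambda=(\rho',\beta)\,\rho+(\rho,\beta)\,s_\beta\rho'$$
is orthogonal to $\beta$. We claim that $(\lambda,\alpha)>0$ for $\alpha\in N\setminus\{\beta\}$.

It suffices to find $\alpha'\in\{\alpha,s_\beta\alpha\}$ with $(\rho,\alpha')>0$ and $(\rho',s_\beta\alpha')>0$. If $(\alpha,\beta)\le0$, take $\alpha'=\alpha$. If $(\alpha,\beta)=1$, then $\beta-\alpha\notin N$, so $\alpha-\beta$ pairs positively with $\rho$ or with $\rho'$. Take $\alpha'=\alpha-\beta$ or $\alpha'=\alpha$, respectively.

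Thus $\lambda$ grades $\mathbb C[\Omega_\beta]$ nonnegatively, with degree zero part $\mathbb C[x_\beta^{\pm1}]$. The positive part $\mathfrak a$ is the ideal of $C_\beta\setminus0$. By Lemma 3.1, the $x_\gamma$ with $\gamma\sim\beta$ generate $\mathfrak a/\mathfrak a^2$. So they generate the algebra over its degree zero part. There are $d-1$ of them, so they are algebraically independent. ∎

In particular, $\pi$ is birational onto its image. Note also that $d\ge3$, since $\Gamma$ contains a 4-cycle.

For a $T$-stable prime divisor $D\subset Y$, put $O(D)=\{\alpha\in E:C_\alpha\not\subset D\}$.

**Lemma 5.2.** *A vertex with two neighbours in $O(D)$ belongs to $O(D)$. No set $\tau_\beta$ is contained in $O(D)$.*

*Proof.* Suppose $C_\alpha\subset D$. In $\Omega_\alpha$, the divisor $D$ is defined by a $T$-eigenfunction $F$ vanishing on $C_\alpha$. If $\gamma\sim\alpha$ and $\gamma\in O(D)$, then $D$ does not contain the coordinate surface with coordinates $x_\alpha,x_\gamma$, whose closure contains $C_\gamma$. So $F$ has a monomial $x_\alpha^ix_\gamma^j$ with $j>0$. Two such neighbours would give a linear relation among three elements of $E$. This proves the first assertion.

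Suppose $\tau_\beta\subset O(D)$ and $\gamma\sim\beta$. By $(\square)$, each element of $\tau_\gamma\setminus\tau_\beta$ has two neighbours in $\tau_\beta$. Hence $\tau_\gamma\subset O(D)$, and by connectedness $O(D)=E$. But $D$ has positive dimension, so it contains an axis. ∎

## 6. Identification of the slice

**Proposition 6.1.** *The map $\pi$ embeds $Y$ as a minuscule cone with weight graph $\Gamma$.*

We treat the three cases of Proposition 4.5.

### Case (i): a grid

Let $\Gamma$ have $a$ rows and $b$ columns, so that $d=a+b-1$.

By Lemma 5.2, each component of $\{x_\beta=0\}$ contains an axis $C_\gamma$ with $\gamma\sim\beta$. In $\Omega_\gamma$, the function $x_\beta$ is a coordinate. So $\operatorname{div}x_\beta$ is reduced, and each such axis lies in exactly one of its components. If there are $c$ components, Lemma 5.1 gives $\operatorname{Cl}(Y)\cong\mathbb Z^{c-1}$. Hence $c$ does not depend on $\beta$.

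We show that $c\ge2$. Order $E$ by the values of $f/\mathrm{ht}$, for a generic linear form $f$. Let $\beta$ be the lowest vertex. For $\gamma\in E$, grade $\mathbb C[\Omega_\gamma]$ by the form
$$f-\frac{f(\gamma)}{\mathrm{ht}(\gamma)}\,\mathrm{ht}.$$
For $\alpha\in E$, the function $x_\alpha$ has negative degree exactly when $\alpha$ is lower than $\gamma$. By Lemma 5.1, every $\gamma\ne\beta$ therefore has a lower neighbour. If it has only one, say $\eta$, let $D_\gamma$ be the closure of $\Omega_\gamma\cap\{x_\eta=0\}$. This prime divisor contains $C_\gamma$, and all $x_\alpha$ with $\alpha$ lower than $\gamma$ vanish on it. So it is a component of $\operatorname{div}x_\beta$, and $C_\gamma$ is its lowest axis.

Let $\gamma$ be the lowest vertex outside the row of $\beta$. It has exactly one lower neighbour, which lies in that row. Likewise, the lowest vertex $\gamma'$ outside the column of $\beta$ has exactly one lower neighbour, which lies in that column. If $\gamma=\gamma'$, this neighbour would be $\beta$, although $\gamma$ lies in neither its row nor its column. Hence $D_\gamma\ne D_{\gamma'}$, and $c\ge2$.

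Now let $\beta$ be arbitrary, and let $D$ be a component of $\operatorname{div}x_\beta$. By Lemma 5.2, $O(D)$ is $\{\beta\}$, the row of $\beta$, or the column of $\beta$. The first case would leave no neighbouring axis for a second component. So there are exactly two components, one for the row and one for the column.

If $\alpha\in O(D)$, then $D$ misses $\Omega_\alpha$, because the grading in Lemma 5.1 contracts $\Omega_\alpha$ onto $C_\alpha\setminus0$. So $D$ is also a component of $\operatorname{div}x_\alpha$. Thus the row component depends only on the row, and the column component only on the column. Indexing coordinates by rows and columns, we get
$$\operatorname{div}x_{ij}=D_i+D'_j.$$

Therefore $x_{ij}x_{11}/(x_{i1}x_{1j})$ is a unit of the positively graded ring $A$, hence a constant. After rescaling coordinates, $\pi$ maps $Y$ into the $a\times b$ matrices of rank at most one. That variety is normal of dimension $d$, and $\pi$ is finite and birational onto it. So $\pi$ is an isomorphism onto it.

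### Case (ii): a single interval

Here $|E|=d+1$, so $\pi(Y)$ is a hypersurface. Its reduced equation $F$ is a $T$-eigenvector. Since $(\beta,\theta)=|\theta|^2/2$ for all $\beta\in E$, the polynomial $F$ is homogeneous, say of degree $n$.

By Lemma 5.1, on $\{x_\beta\ne0\}$ this hypersurface is the graph of $x_{\beta^*}$ as a function of the other coordinates. So $\partial F/\partial x_{\beta^*}$ is nonzero on $C_\beta\setminus0$, and $F$ contains the monomial $x_\beta^{n-1}x_{\beta^*}$. It likewise contains $x_\beta x_{\beta^*}^{n-1}$. Comparing weights gives $n=2$.

Thus $F$ is a linear combination of the products $x_\beta x_{\beta^*}$, with all coefficients nonzero. This quadric cone is normal, so $\pi$ is an isomorphism onto it.

### Case (iii): every triangle has zero or two long edges

Let $h,h'$ be as in Lemma 4.7. The weights of $A$ lie in $\mathbb ZE$, by Lemma 5.1. They also lie in the convex cone spanned by $E$, since $A$ is a domain and $\pi$ is finite. So $h$ defines a grading $A=\bigoplus_{n\ge0}A_n$ with $A_0=\mathbb C$.

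If $\alpha\in N$ and $x_\alpha$ is a nonzero element of $A_1$, then $\alpha$ lies in the convex hull of $E$. All roots have the same length, so $\alpha\in E$. Hence the $x_\beta$, $\beta\in E$, form a basis of $A_1$.

*Step 1. If $\varepsilon$ is at distance two from $\alpha$, then $x_\alpha x_\varepsilon$ is a polynomial in the $x_\gamma$ with $\gamma\in\tau_\alpha$.*

Expand $x_\varepsilon$ in the coordinates of $\Omega_\alpha$. By the grading, each monomial has the form $x_\alpha^{1-m}x_{\gamma_1}\cdots x_{\gamma_m}$ with $\gamma_i\sim\alpha$. Comparing weights gives
$$\varepsilon-\alpha=\sum_{i=1}^m(\gamma_i-\alpha).$$
Edge vectors at $\alpha$ have pairwise nonnegative inner products, by (5) and because triangles are acute. So $6\ge|\varepsilon-\alpha|^2\ge2m$.

If $m=3$, all three edges are short, so $h'(\varepsilon-\alpha)=0$. But then $|\varepsilon-\alpha|^2=6$, so a path of length two from $\alpha$ to $\varepsilon$ has exactly one long edge. This gives $h'(\varepsilon-\alpha)=\pm1$, a contradiction. Hence $m\le2$, as required.

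*Step 2. For $\gamma\sim\alpha$, the vector field $\xi=x_\alpha\,\partial/\partial x_\gamma$ on $\Omega_\alpha$ extends to $Y$.*

Let $\eta\sim\alpha$ and $\varepsilon\in\tau_\eta$. Then $\varepsilon$ is at distance at most two from $\alpha$. By Step 1,
$$\xi(x_\varepsilon)=\partial(x_\alpha x_\varepsilon)/\partial x_\gamma\in A.$$
So $\xi$ is regular on $\Omega_\eta$. By Lemma 5.2, the complement of $\bigcup_{\eta\in\tau_\alpha}\Omega_\eta$ contains no divisor. By normality, $\xi$ is a derivation of $A$. It has degree zero.

*Step 3. The variety $Z=\operatorname{Proj}A$ is homogeneous.*

Let $H$ be the identity component of the group of graded automorphisms of $A$. It is a linear algebraic group, and its Lie algebra consists of the degree zero derivations. The variety $Z$ is covered by the affine spaces $\Omega_\alpha/\mathbb C^*$. On each of them, the derivations of Step 2 induce all the coordinate vector fields. So every $H$-orbit is open, and $Z$ is a flag variety of $H$.

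*Step 4. The cone is minuscule.*

The map $Y\setminus0\to Z$ is a principal $\mathbb C^*$-bundle. By normality, $A=\bigoplus_nH^0(Z,\mathcal L^n)$ for an ample line bundle $\mathcal L$. By the Borel–Weil theorem, $A_1$ is irreducible and generates $A$. Thus $H$ is reductive, and $\pi$ embeds $Y$ as the cone of highest weight vectors in $A_1^*=\mathbb C^E$.

The Euler characteristic of $Z$ is the number of its $T$-fixed points, namely $|E|=\dim A_1$. It is also the number of extremal weights of $A_1$. So all weights are extremal.

The non-simply-laced minuscule modules are the spin module of $B_n$ and the standard module of $C_n$. Their cones are preserved by larger groups, of types $D_{n+1}$ and $A_{2n-1}$. Since $H$ is the full connected group of graded automorphisms, it is simply laced.

Finally, a maximal torus of $H$ containing the image of $T$ preserves each axis. The plane spanned by two axes lies in the cone exactly when their weights for this torus differ by a root of $H$. By (2), this also happens exactly when the two vertices are adjacent in $\Gamma$. This proves Proposition 6.1. ∎

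## 7. Proofs of Theorem A and Corollary C

By Proposition 6.1 and Lemma 2.2, $\Gamma$ determines $Y$. In cases (i) and (ii), the cone is in the first two rows of the table. In case (iii) without long edges, Lemma 4.7 gives $Y\cong\mathcal C(\Delta,\beta)$, where $\Delta$ is the diagram of a subsystem of $\Phi$.

Suppose there is a long edge $\beta\gamma$. If $\Gamma$ had diameter at least three, Lemma 2.2 would give pairwise nonadjacent neighbours $\gamma,\eta,\eta'$ of $\beta$. Then $\eta'$ would violate Lemma 4.2 for $I(\gamma,\eta)$. So the diameter is two, and all the varieties listed in Lemma 2.2(2) appear in the table.

A root system of type D contains no subsystem of type E. In the absence of long edges, $\Delta$ is then of type A or D. In their presence, Lemma 4.4 excludes $\mathbb S_5$ and $E_6/P_1$. So only the first two rows occur in type D.

To realize $\mathcal C(\Delta,\alpha)$, use the construction of Brion and Polo [BP]. Take $G$ of type $\Delta$, and let $P\supset B$ have Levi subgroup $L$. Let $\Lambda\subset G/P$ be the Schubert curve. Then $P\Lambda=L\Lambda$ is a Schubert variety, consisting of the base point and one other $P$-orbit. It meets the opposite big cell in $\exp(L\cdot\mathfrak g_{-\alpha})\cong\mathcal C(\Delta,\alpha)$. Its preimage in $G/B$ has this cone as its slice at the longest element of the Weyl group of $L$.

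The first row also occurs in type D, through Levi subgroups of type A. This proves Theorem A. ∎

For Corollary C, the table gives $r\le3$. The class group of the cone is
$$\operatorname{Pic}(Z)/\mathbb Z\,\mathcal O(1,\dots,1)\cong\mathbb Z^{r-1}.$$
The cone is Cohen–Macaulay, so it is Gorenstein exactly when the $Z_i$ have equal Fano indices. The indices of $\mathrm{Gr}(k,n)$, $Q^{2m}$, $\mathbb S_n$, $E_6/P_1$ and $E_7/P_7$ are $n$, $2m$, $2n-2$, $12$ and $18$. In each weight graph, the number of triangles on an edge is the index minus two. This proves the first two statements.

The third holds because $Y$ is its own tangent cone. The fourth holds because the local intersection cohomology of a cone over a smooth projective variety is the primitive cohomology of that variety. ∎

## 8. Sufficiency in Theorem B

For $x\le w$, let $n(x)=\ell(x)+|E(x,w)|$. This is the number of $T$-stable curves of $X_w$ through $x$. We use two known results, neither of which was needed above.

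- **Lookup theorem** [GG]. If $n(u)=\ell(w)$ and $n(s_\gamma u)=\ell(w)$ for all $\gamma\in E(u,w)$, then $X_w$ is rationally smooth at $u$.
- **Peterson's theorem** [CK]. In simply laced type, rationally smooth points of Schubert varieties are smooth.

Assume that $\Gamma$ satisfies the conditions of Theorem B. Then $|E|>d$, so $X_w$ is singular at $v$. It remains to prove that $X_w$ is smooth at each $u=s_\beta v\le w$ covering $v$. By Lemmas 2.1 and 4.1, adjacent vertices have nonnegative inner product.

Let $V$ be a root plane containing $\beta$. By the rank two description, $Y^V$ has a unique component containing $C_\beta$. This component is $C_\beta$ itself if $V$ contains no neighbour of $\beta$. Otherwise $V$ contains exactly one neighbour $\gamma$, and the component is a smooth surface $\Sigma_\gamma$. Accordingly, $|E(u,w)\cap V|$ is $0$ or $1$. Summing over $V$ gives $|E(u,w)|=d-1$, that is, $n(u)=\ell(w)$.

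**Claim.** *For each three-dimensional $V\ni\beta$ spanned by roots, $Y^V$ is smooth along $C_\beta\setminus0$.*

The map $Y_{u,w}\to\mathbb C^{E(u,w)}$ is finite and surjective. By (1) and the going-down theorem, each component of $Y_{u,w}^V$ has dimension
$$|E(u,w)\cap V|=|\tau_\beta\cap V|-1.$$
It therefore contains all the axes indexed by $E(u,w)\cap V$. These components correspond to the maximal $z\in J_V$ above $s_\beta v_V$, and so to the components $Y'=Y_{v_V,z}$ of $Y^V$ containing $C_\beta$. It follows that each such $Y'$ has dimension $|\tau_\beta\cap V|$ and contains every $\Sigma_\gamma$ with $\gamma\in V$.

Suppose $Y'$ is smooth. Then its axes are indexed by $\tau_\beta\cap V$, which is a clique. These roots have nonnegative inner products, so no sum of two or more of them is a root. Hence all other coordinates vanish on $Y'$, and $Y'=\mathbb C^{\tau_\beta\cap V}$. So at most one $Y'$ is smooth.

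Suppose $Y'$ is singular. Apart from the pairs in (4), the singular pairs $(v_V,z)$ are $(1234,3412)$ and $(y,4231)$ with $y\in\{1234,2134,1243\}$. In the first, the axis root $13$ is a sum of two elements of $N$. In the others, the same holds for $14$. By (3), each would give an edge of inner product $-1$. So $Y'$ is one of the cones (4). It is determined by $v_V$, so at most one $Y'$ is singular.

Suppose both kinds occur. Then $\tau_\beta\cap V=\{\beta,\gamma,\delta\}$ with $\gamma\sim\delta$. The fourth axis of the cone has root $\varepsilon=\gamma+\delta-\beta$, adjacent to $\gamma$ and $\delta$. If $\beta\not\sim\varepsilon$, then $(\square)$ at $\gamma$ would give $\delta\not\sim\gamma$. So both diagonals of the 4-cycle are edges of $\Gamma$.

For $z=3412$ this is impossible, because the diagonals have inner product $-1$. For $z=4231$, the edge $\{13,24\}$ gives $4321\in J_V$, contradicting the maximality of $z$. So $Y'$ is unique and is smooth away from $0$. This proves the claim.

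Every root plane $V_0$ either contains $\beta$ or lies in such a $V$. Hence the fixed locus of $S_{V_0}$ in $X_w$ is smooth at $u$.

Let $\gamma\in E(u,w)\cap V_0$. Every component of this fixed locus through $s_\gamma u$ also contains $u$. So one smooth Schubert variety of rank two is the only component through either point. The fixed locus therefore has equally many $T$-stable curves through $u$ and through $s_\gamma u$. Summing over the planes $V_0\ni\gamma$ gives
$$n(s_\gamma u)=n(u)=\ell(w).$$
By the two quoted theorems, $X_w$ is smooth at $u$. This completes the proof of Theorem B. ∎
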